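# Rigidity of proper holomorphic self-mappings of smoothly bounded pseudoconvex domains without boundary regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that every proper holomorphic self-mapping $f$ of a smoothly bounded pseudoconvex domain $D\subset\mathbf C^n$, $n\ge2$, is an automorphism. We study this problem with no assumption on the boundary behaviour of $f$ or on the Levi degenerate points of $D$. We prove the conjecture when some orbit of $f$ has a limit point in $D$. We also prove it for all $f$ when, on some open set of strongly pseudoconvex boundary points, every local CR symmetry comes from a unitary symmetry of $D$. The main tool is a lower bound for the Jacobian of a proper mapping that does not depend on its degree.

## 1. Introduction

The subject begins with the following theorem.

**Theorem 1.A** (Alexander [1]). *For $n\ge 2$, the only proper holomorphic self-mappings of the unit ball in $\mathbf C^n$ are its automorphisms.*

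The same is expected of every smoothly bounded pseudoconvex domain; see [11, 16]. Here "smooth" means $C^\infty$. The classical result in this direction is:

**Theorem 1.B** (Bedford and Bell [2]). *Alexander's theorem holds for bounded pseudoconvex domains with real-analytic boundary in $\mathbf C^n$, $n\ge2$.*

Coupet, Pan and Sukhov [8] treated quasi-circular domains of finite type in $\mathbf C^2$. Janardhanan [11] treated balanced domains of finite type with a plurisubharmonic defining function. Opshtein studied the problem through iteration and obtained:

**Theorem 1.C** (Opshtein [14]). *Let $D\subset\mathbf C^2$ be smoothly bounded and pseudoconvex. A proper holomorphic self-mapping of $D$ which is smooth up to the boundary and has recurrent dynamics is an automorphism.*

All these results use the smooth extension of the mapping to the whole boundary. The standard route to that extension is global regularity of the Bergman projection, which can fail [7].

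Boundedness also matters. Tu and Wang [17] proved Alexander's theorem for the unbounded Fock–Bargmann–Hartogs domains $\{\|w\|^2<e^{-\mu\|z\|^2}\}\subset\mathbf C^n\times\mathbf C^m$ with $m\ge2$. For $m=1$ they found the branched self-mapping
$$(z,w)\mapsto(\sqrt2\,z,\;w^2).\tag{1.1}$$
This mapping has a fixed point, and it wraps the orbits of a circle action twice. We show that neither mechanism can produce a counterexample on a smoothly bounded pseudoconvex domain.

Let $S$ be the set of strongly pseudoconvex points of $bD$. It is open and nonempty. Let $G$ be the identity component of the group of unitary maps preserving $D$, and regard its Lie algebra $\mathfrak g$ as a space of linear vector fields. A *hidden symmetry* at $p\in S$ is a germ at $p$ of a smooth infinitesimal CR automorphism of $bD$ that does not belong to $\mathfrak g$. We write $f^k$ for the $k$-th iterate of $f$.

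**Theorem 1.1.** *Let $D\subset\mathbf C^n$, $n\ge2$, be a smoothly bounded pseudoconvex domain, and let $f:D\to D$ be a proper holomorphic mapping. Then $f$ is an automorphism in each of the following cases:*

*(a) some orbit $\{f^k(z)\}$ has a limit point in $D$;*

*(b) there is a nonempty open subset of $S$ at no point of which $bD$ has a hidden symmetry.*

Part (a) extends Theorem 1.C to all dimensions and removes its regularity hypothesis. Part (b) is a condition on an arbitrarily small piece of the boundary. It holds, for instance, if $2n-1$ scalar CR invariants have independent differentials at a single point. It also allows symmetric domains, such as Hartogs and circular domains. The rest of the boundary is unrestricted and may contain complex varieties and open Levi-flat parts.

Theorem 1.1 does not settle the whole conjecture. It leaves the case in which all orbits tend to the boundary and, at the same time, hidden symmetries exist on a dense open subset of $S$.

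The key estimate concerns arbitrary proper mappings. We write $J_F=\det F'$.

**Theorem 1.2.** *Let $D,D'\subset\mathbf C^n$, $n\geq2$, be smoothly bounded pseudoconvex domains, and let $B\subset D$ be a closed ball. For every $x\in D$ close enough to a given strongly pseudoconvex point of $bD$, there is $c>0$ such that*
$$|J_F(x)|\ \ge\ c\,\Big(\min_{z\in B}\operatorname{dist}(F(z),bD')\Big)^{(n+1)/2}$$
*for all proper holomorphic mappings $F:D\to D'$, of whatever degree.*

Thus a limit of proper mappings $D\to D'$ either maps into $bD'$ or has a Jacobian that is not identically zero. Theorem 1.2 can be viewed as a quantitative form of the theorem of Diederich and Fornæss [10] that proper mappings from strongly pseudoconvex domains are unbranched.

For mappings that are smooth up to the boundary, part of the argument does not need pseudoconvexity.

**Theorem 1.3.** *Let $D\subset\mathbf C^n$, $n\ge 2$, be any smoothly bounded domain. Suppose that on some nonempty open subset of $S$ there is no nonzero germ of an infinitesimal CR automorphism. Then every proper holomorphic self-mapping of $D$ that is smooth on $\overline D$ is an automorphism.*

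**Example.** The remaining case of the conjecture cannot be decided by looking only near the limit of the orbits. Let $\Delta$ be the unit disc, let $0<a<1$, and put $R(z)=z(z+a)/(1+az)$. The Koenigs function $h=\lim a^{-k}R^k$ is holomorphic on $\Delta$, with $h\circ R=ah$ and $h'(0)=1$. Set
$$\Omega=\{(z,w)\in\Delta\times\mathbf C:\ \operatorname{Re}w>|h(z)|^2\},\qquad f(z,w)=(R(z),a^2w).$$
The substitution $w\mapsto w/(1+w)$ makes $\Omega$ a bounded pseudoconvex domain. The mapping $f$ is proper on $\Delta\times\mathbf C$ and $f^{-1}(\Omega)=\Omega$, so $f$ is a proper self-mapping of $\Omega$ of degree $2$. Its iterates converge to the origin, where $b\Omega$ is real-analytic and strongly pseudoconvex. In particular, the Wong–Rosay type statement of [15] requires a hypothesis on the rest of the boundary. We do not use that statement.

The proofs have three steps.

First, we prove that Hopf's lemma holds in the logarithmic mean along analytic discs, with a constant independent of the disc. Applied to discs attached to $S$, this gives Theorem 1.2 and then Theorem 1.1(a).

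Second, we apply the same lemma to the inverse branches of $f^k$, where $f$ has degree $d$. It shows that a suitable point of $S$ has at least $d^k/3$ preimages at which the Levi form is at least $e^{-Ck}$.

Third, these preimages are all CR equivalent. We show that they lie on only $e^{o(k)}$ orbits of $G$. If $d\geq 2$, then $f^k$ must wrap the orbits exponentially often, as in (1.1), and this contradicts Theorem 1.2. The use of CR invariants to obstruct mappings goes back to Burns, Shnider and Wells [5]. Counting by Taylor approximation and semialgebraic geometry is Yomdin's method [19].

## 2. Preliminaries

Let $\rho$ be a smooth $G$-invariant defining function of $D$. Put $\delta=-\rho$, which is comparable on $D$ to the distance from $bD$. We write $\mathcal Lu(v)=\sum u_{i\bar j}v_i\bar v_j$. Primes refer to $D'$. The positive constants $c,C$ may change from line to line, but they never depend on the index $k\ge1$ of an iterate. Except in §2.4 and in the proof of Theorem 1.3, all domains are pseudoconvex.

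On $bD$ put
$$\Lambda=-\det\begin{pmatrix}\rho&\rho_{\bar j}\\ \rho_i&\rho_{i\bar j}\end{pmatrix}.$$
This is $|\partial\rho|^2$ times the determinant of the Levi form. Suppose that $\Phi$ is holomorphic on $D$ near a boundary point, smooth up to $bD$ there, and satisfies $\rho'\circ\Phi=\lambda\rho$. The chain rule gives
$$|J_\Phi|^2\,\Lambda'\circ\Phi=\lambda^{n+1}\Lambda\quad\text{on }bD.\tag{2.1}$$

### 2.1. The boundary distance along the iterates

**Lemma 2.1.** *There are a smooth $(1,0)$-form $a$ on $\overline D$ and a constant $C_1$ such that, with $u=\log\delta$,*
$$\mathcal L\rho(v)\ge 2\operatorname{Re}\big(\partial\rho(v)\overline{a(v)}\big)-C_1\delta|v|^2,\tag{2.2}$$
$$\mathcal Lu(v)\le-|\partial u(v)-a(v)|^2+C_1|v|^2\tag{2.3}$$
*on $D$, for all $v\in\mathbf C^n$.*

**Proof.** Let $H$ be the Hermitian form $(\rho_{i\bar j})$. Near $bD$ choose a smooth $(1,0)$-field $N$ with $\partial\rho(N)=1$, and write $v=v_t+\partial\rho(v)N$. With $a(v)=H(v_t,N)+\frac12\partial\rho(v)H(N,N)$ we have
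$$\mathcal L\rho(v)=\mathcal L\rho(v_t)+2\operatorname{Re}\big(\partial\rho(v)\overline{a(v)}\big).$$
The first term is nonnegative on $bD$, so it is at least $-C\delta|v|^2$ nearby. Cutting off $a$ and enlarging the constant gives (2.2). Since $\mathcal Lu=\mathcal L\rho/\rho-|\partial u|^2$, completing the square gives (2.3). ∎

By (2.3), $\mathcal Lu\le-\frac12|\partial u|^2+C|v|^2$. Hence, for large $M$ and small $\eta>0$, the function $\hat u=u-M|z|^2$ satisfies
$$\mathcal L\hat u\le-\eta|\partial\hat u|^2.\tag{2.4}$$
Thus $V=e^{\eta\hat u}$ is plurisuperharmonic and comparable to $\delta^\eta$. This is the Diederich–Fornæss function [9]. Inequality (2.4) is preserved by holomorphic substitutions and by taking averages.

Fix a closed ball $B\subset D$. Comparison with a harmonic function on $D\setminus B$ and Hopf's lemma show that every positive continuous superharmonic function $h$ on $D$ satisfies
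$$h\ge c\,\delta\,\min_Bh\quad\text{on }D,\tag{2.5}$$
with $c$ independent of $h$.

A proper self-mapping $f$ is a branched covering of some finite degree $d$, and it is an automorphism if $d=1$. Put $Lh(z)=d^{-1}\sum_{f(y)=z}h(y)$, counting multiplicities.

**Lemma 2.2.** *(i) On each compact subset of $D$, we have $\log\delta\circ f^k\ge-Ck$ and $L^k\log\delta\ge-Ck$.*

*(ii) Each $q\in S$ has a neighbourhood $W$ such that $\delta(y)\le e^{Ck}\delta(f^k(y))$ whenever $y\in D$ and $f^k(y)\in W$.*

**Proof.** (i) Let $h_k$ denote either $V\circ f^k$ or $\exp(\eta L^k\hat u)$. These functions are positive and continuous. By (2.4) they are superharmonic; the critical values are removable. In both cases
$$\min_Bh_{k+1}\ge\min_{f(B)\cup f^{-1}(B)}h_k\ge c\min_Bh_k$$
by (2.5). So $\min_Bh_k\ge e^{-Ck}$, and one more use of (2.5) proves (i).

(ii) Let $\rho_1$ be a strictly plurisubharmonic defining function near the closed ball $\overline{B(q,r)}$. Let $\chi\ge0$ be smooth, equal to $0$ near $q$ and to $1$ outside $B(q,r/2)$. For small $\varepsilon>0$, the function $\max(\rho_1-\varepsilon\chi,-\varepsilon/2)$ extends by $-\varepsilon/2$ to a negative plurisubharmonic function $\psi$ on $D$. Near $q$ we have $-\psi\le C\delta$.

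By (2.5), $-\psi\ge c\delta$ on $D$. So $-\psi\circ f^k\ge e^{-Ck}$ on $B$, by (i). Applying (2.5) to $-\psi\circ f^k$ gives (ii). ∎

### 2.2. A Hopf lemma in the mean

Applied to $V$, Hopf's lemma loses a power of the distance. The next lemma shows that nothing is lost on average.

**Lemma 2.3.** *Let $X$ be a Riemann surface, possibly disconnected. Let $\pi:X\to\Delta$ be proper and holomorphic of degree $N$, and let $\Phi:X\to D$ be holomorphic. For $s>0$ put*
$$m(s)=\frac1{2\pi N}\int_0^{2\pi}\sum_{\pi(p)=e^{-s-i\vartheta}}\log\delta(\Phi(p))\,d\vartheta .$$
*Then $m(s)\ge m(1)+\log s-C$ for $0<s\le1$, where $C$ depends only on $D$.*

**Proof.** Write $\mathcal M[h](s)$ for the corresponding mean of a smooth function $h$ on $X$. Use the local coordinate $\tau=s+i\vartheta$, where $\pi=e^{-\tau}$. By Green's formula, $\mathcal M[h]'(s)$ is $-1/(2\pi N)$ times the integral of the Laplacian of $h$ over $\{|\pi|<e^{-s}\}$. Thus $\mathcal M[h]$ is $C^1$. Outside a discrete set of values of $s$ it is smooth, and
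$$\mathcal M[h]'=2\mathcal M[h_\tau],\qquad \mathcal M[h]''=4\mathcal M[h_{\tau\bar\tau}].$$

Put $E=\mathcal M[|\Phi|^2]$ and $\beta=2\mathcal M[a(\Phi_\tau)]$. Then $0\le E\le\sup_D|z|^2$ and $E'\le0$. Up to normalization, $\beta$ is the integral of $\Phi^*a$ over $\{|\pi|=e^{-s}\}$, and $|E'|$ is the area of $\Phi$ on $\{|\pi|<e^{-s}\}$. Stokes' theorem therefore gives $|\beta|\le C|E'|$.

By (2.3) and the Cauchy–Schwarz inequality,
$$m''\le-|m'-\beta|^2+C_1E''.$$
So $\nu=m-C_1E$ is concave. It has a finite limit as $s\to\infty$, hence $\nu'\ge0$. Also $|m'-\beta|\ge\nu'-C_2|E'|$, with $C_2$ depending only on $D$. It follows that
$$\nu''\le-(\nu')^2+2C_2|E'|\,\nu'.$$

For $y=e^\nu$ this says that $y'e^{2C_2E}$ is nonincreasing. Since $E$ is bounded, $y'(s)\ge c\,y'(s')$ whenever $s<s'$, where $0<c\le1$ depends only on $D$. For $0<s\le 1$ we obtain
$$y(s)\ge c\,s\,y'(s),\qquad y(1)\le y(s)+c^{-1}y'(s)\le 2c^{-2}\,y(s)/s .$$
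Taking logarithms proves the lemma. ∎

### 2.3. Mappings and inverse branches near strongly pseudoconvex points

We use the following local extension theorem.

**Theorem 2.4** (Bell [3]). *A proper holomorphic mapping between smoothly bounded pseudoconvex domains in $\mathbf C^n$ extends smoothly to the boundary near every strongly pseudoconvex point of the source.*

We need a counterpart for the inverse branches. Its proof follows Bell's method.

**Lemma 2.5.** *Let $F:D\to D$ be proper of degree $N$. There is an open set $S_F\subset S$, of full surface measure in $S$, with the following property. Near each $x\in S_F$, the mapping $F$ has $N$ holomorphic inverse branches $g_1,\dots,g_N$ that are smooth up to $bD$. Their Jacobians do not vanish, and the points $g_j(x)$ are distinct.*

**Proof.** Let $P$ and $K$ be the Bergman projection and kernel of $D$, and let $q\in S$. The subelliptic estimate at $q$ gives $\|\chi Pv\|_s\le C_s\|v\|_{s+2}$ in Sobolev norms, for a cutoff $\chi$ near $q$ [12]. Now $K(\cdot,\zeta)$ is the projection of a radial bump function centred at $\zeta$. Hence, for $w\in D$ near $q$ and all $\zeta\in D$,
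$$|\partial_w^\gamma K(w,\zeta)|\le C_\gamma\,\delta(\zeta)^{-M_\gamma}.\tag{2.6}$$

Away from the critical values, let $g_j$ be the local inverses of $F$ and put $U_j=J_{g_j}$. For a holomorphic polynomial $h$, the function $Th=\sum_jU_j\,h\circ g_j$ is square integrable, so it extends holomorphically to $D$. By Bell's lemma [3], $h=P\varphi$ for some $\varphi\in C^\infty(\overline D)$ vanishing on $bD$ to any prescribed order. A change of variables gives
$$Th(w)=\int_DK(w,F(z))\overline{J_F(z)}\,h(z)\,dV=\int_DK(w,F(z))\overline{J_F(z)}\,\varphi(z)\,dV .$$
The second equality holds because $J_F\,K(F(\cdot),w)$ lies in the Bergman space. By (2.5), $\delta\circ F\ge c_F\delta^{1/\eta}$, and $J_F\in L^2(D)$. So (2.6) shows that $Th$ is smooth on $D\cup S$.

Choose a linear function $h$ that separates the $N$ points of some fibre of $F$, and write $h_j=h\circ g_j$. The Hankel determinant
$$\mathcal H=\det\big(T(h^{i+l})\big)_{0\le i,l<N}=\prod_jU_j\cdot\prod_{i<j}(h_i-h_j)^2$$
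is holomorphic on $D$, smooth on $D\cup S$, and not identically zero. By the boundary uniqueness theorem, $\mathcal H\neq0$ almost everywhere on $S$.

The coefficients of $\prod_j(Y-h_j)$ solve a linear system with this Hankel matrix and with right side consisting of values of $T$. They are therefore smooth up to the boundary where $\mathcal H\ne0$. The discriminant of this polynomial is also nonzero almost everywhere on $S$. Let $S_F$ be the set where both it and $\mathcal H$ are nonzero.

Near a point of $S_F$ the roots $h_j$ are distinct and smooth up to the boundary. We can solve the Vandermonde systems
$$\sum_jU_jh_j^l=T(h^l),\qquad \sum_jU_j\,(z_i\circ g_j)\,h_j^l=T(z_ih^l),\qquad 0\le l<N.$$
So $U_j$ and $U_jg_j$ are smooth. Finally $U_j\neq0$, because $\mathcal H\ne0$. ∎

Each $g_j$ is thus a local diffeomorphism of $\overline D$. In particular $g_j(x)\in S$, and $F$ is a local diffeomorphism at $g_j(x)$. Define $\ell_j>0$ by $\rho\circ g_j=\ell_j\rho$, and let $A_j$ be the Jacobian of $g_j|_{bD}$ with respect to surface measure $\sigma$. Then $|J_{g_j}|^2$ is comparable to $\ell_jA_j$. By (2.1), uniformly in $F$,
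$$\Lambda(g_j(x))\,A_j(x)\asymp\ell_j(x)^n\Lambda(x).\tag{2.7}$$

Near $q\in S$, choose holomorphic coordinates centred at $q$ in which $D$ is strongly convex and the $z_1$-axis is tangent to $bD$. For $x\in D$ close to $q$, the line through $x$ parallel to the $z_1$-axis cuts out a small smoothly bounded convex disc. Its boundary lies in $S$. We call this disc the *slice* through $x$.

**Proposition 2.6.** *Let $f:D\to D$ be proper of degree $d$, and let $U\subset S$ be open and nonempty. There are a compact set $\Sigma\subset U$ and a constant $C$ with the following property. For every $k$ there is $x\in\Sigma\cap S_{f^k}$ such that at least $d^k/3$ of the inverse branches of $f^k$ satisfy*
$$\Lambda(g_j(x))\ge e^{-Ck},\qquad \ell_j(x)\le e^{Ck}.$$

**Proof.** Take $q\in U$ and $W$ as in Lemma 2.2(ii). Choose a family of slices inside $W$ with boundaries in $U$, indexed by their last $n-1$ coordinates $b$ in a small closed ball. Parametrize them by Riemann maps $\varphi_b$ depending smoothly on $b$. Then $(b,\vartheta)\mapsto\varphi_b(e^{i\vartheta})$ is a diffeomorphism onto a compact set $\Sigma\subset U$.

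Give $\Sigma$ the probability measure induced by $db\,d\vartheta$, which is comparable to $\sigma$. Put $F=f^k$ and $N=d^k$. Let $\mathbb E$ denote the mean over $x\in\Sigma\cap S_F$ and over the $N$ branches at $x$.

For almost every $b$, almost all of the boundary of the slice lies in $S_F$. For such $b$, apply Lemma 2.3 to the normalization of the curve
$$\{(\zeta,z)\in\Delta\times D:\ \varphi_b(\zeta)=F(z)\}.$$
Here $m(s)$ is the mean of $(L^k\log\delta)\circ\varphi_b$ over $|\zeta|=e^{-s}$. Lemma 2.2(i) gives $m(1)\ge-Ck$. Since $\delta\circ\varphi_b\le Cs$ on that circle, the mean of $\log(\delta\circ g_j/\delta)$ over its image and over $j$ is at least $-Ck$.

By Lemma 2.2(ii), the integrand is at most $Ck$. We let $s\to0$, apply Fatou's lemma, and integrate in $b$. This gives
$$\log\ell_j\le Ck,\qquad \mathbb E\log\ell_j\ge-Ck.$$
By Markov's inequality, $\log\ell_j\ge-5Ck$ with probability at least $2/3$.

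Distinct pairs $(x,j)$ give distinct points $g_j(x)$. The area formula therefore gives $\mathbb E A_j\le C\sigma(bD)/N$. So $A_j$ is bounded by a fixed constant with probability at least $2/3$.

Both bounds hold with probability at least $1/3$. Hence at some point $x$ they hold for at least $N/3$ branches, and (2.7) completes the proof. ∎

### 2.4. Counting CR equivalent boundary points

In this subsection $D$ is any smoothly bounded domain.

Let $\theta=d^c\rho|_{bD}$. On $S$, let $\kappa$ be the norm of the Chern–Moser tensor with respect to $\theta$ if $n\ge3$, and the square root of the norm of Cartan's tensor if $n=2$ [6, 18]. If $\theta$ is multiplied by a positive function, then $\kappa$ is divided by that function. Thus $\kappa\theta$ is a CR invariant contact form on $\{\kappa>0\}$, and its Webster metric $g_*$ is a CR invariant Riemannian metric. For the inverse branches above,
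$$\kappa(g_j(x))\,\ell_j(x)=\kappa(x).\tag{2.8}$$
By a *scalar invariant* we mean a $U(n-1)$-invariant real polynomial in the components, in a unitary frame, of the Tanaka–Webster curvature and torsion of $\kappa\theta$ and their covariant derivatives.

**Lemma 2.7.** *Suppose that a nonempty open set $U_0\subset S$ carries no hidden symmetry. There are a nonempty open set $U\subset U_0\cap\{\kappa>0\}$ and a finite tuple $I$ of scalar invariants such that $I$ has constant rank on $U$ and*
$$\ker dI(x)=T_x(Gx)\qquad(x\in U).$$

**Proof.** If $\kappa$ vanished on an open subset of $U_0$, the boundary would be spherical there. Its local symmetry algebra would have dimension $n^2+2n>\dim G$. So we may assume $\kappa>0$ on $U_0$.

The Tanaka–Webster connection gives an absolute parallelism on the bundle of unitary frames. Let $\mathcal T^s$ be the equivariant map on this bundle formed by the curvature, the torsion and their covariant derivatives of order at most $s$. Over some open subset of $U_0$, and for some $s$, the maps $\mathcal T^s$ and $\mathcal T^{s+1}$ have the same constant rank. By Cartan's theorem [13, Ch. 14], every vector in $\ker d\mathcal T^s$ is then the value of a local vector field preserving the parallelism. Such a field projects to an infinitesimal CR automorphism, hence to an element of $\mathfrak g$.

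Let $I$ be the composition of $\mathcal T^s$ with generators of the algebra of invariant polynomials. These generators separate the orbits of $U(n-1)$. Shrink to an open set $U$ on which $I$ has constant rank.

A vector $v\in\ker dI(x)$ is tangent to a curve along which $I$ is constant. Along any lift of this curve, $\mathcal T^s$ stays in one orbit, so the lift can be chosen with $\mathcal T^s$ constant. Hence $v\in T_x(Gx)$. The reverse inclusion holds because $I$ is $G$-invariant. ∎

On $S$, let $\omega$ be the minimum of $\kappa$ and the least eigenvalue of the Levi form.

**Proposition 2.8.** *Let $U$ be as in Lemma 2.7, and let $\Sigma\subset U$ be compact. For $x\in\Sigma$ and $0<t<1$, let $\mathcal E(x,t)$ be the set of $y\in S$ such that $\omega(y)\ge t$ and the germ $(bD,y)$ is CR diffeomorphic to $(bD,x)$. For every $\varepsilon>0$, the set $\mathcal E(x,t)$ meets at most $C_\varepsilon t^{-\varepsilon}$ orbits of $G$, where $C_\varepsilon$ does not depend on $x$ or $t$.*

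**Proof.** It suffices to treat small $t$.

**Step 1. Polynomial bounds.** Extend $I$ off $bD$ by computing it on the level sets of $\rho$, and put $\Xi=(\rho,I)$. This map is $G$-invariant. For some $r$ we have $\Xi=\Theta(j^r\rho)$, where $j^r\rho$ is the $r$-jet of $\rho$. The map $\Theta$ is smooth and semialgebraic on the open set $\mathcal W$ of jets with nonzero differential, positive definite Levi form and $\kappa>0$. Indeed, $\Theta$ is obtained by rational operations and roots of positive quantities. Likewise $\omega$ and the eigenvalues of $g_*$ relative to the Euclidean metric are positive continuous semialgebraic functions on $\mathcal W$.

Fix a compact semialgebraic neighbourhood of the jets of $\rho$ along $bD$, consisting of jets with nonzero differential. Its intersection with $\{\omega\ge t\}$ is a compact subset of $\mathcal W$. A positive semialgebraic function of $t$ lies between two powers of $t$ as $t\to0$ [4, §2.6]. So there is $p$ such that, for small $t$ and $\omega(y)\ge t$:

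- $g_*$ at $y$ lies between $t^p$ and $t^{-p}$ times the Euclidean metric;
- on $B(y,t^p)$ the map $\Xi$ is defined, and its first and second derivatives are at most $t^{-p}$;
- within distance $t^p$ of the jets of $\rho$ at points of $B(y,t^p)$, the map $\Theta$ is defined and has derivative at most $t^{-p}$.

**Step 2. The orbits are isolated.** Let $y\in\mathcal E(x,t)$, and let $g:(bD,x)\to(bD,y)$ be a CR diffeomorphism. The symmetry algebra at $y$ has dimension $\dim G$ and contains $\mathfrak g$, so it equals $\mathfrak g$. Hence $dg$ maps $T_x(Gx)$ onto $T_y(Gy)$.

The map $g$ preserves $I$ and $g_*$. The nonzero singular values of $dI$ are bounded below on $\Sigma$. Together with Step 1, this gives
$$|dI(y)v|\ge c\,t^p|v|\qquad\text{for }v\in T_y\,bD\text{ orthogonal to }T_y(Gy).$$
The normal component of a vector is controlled by $d\rho$. So, after enlarging $p$,
$$|d\Xi(y)v|\ge t^p|v|\qquad\text{for all }v\in\mathbf C^n\text{ orthogonal to }T_y(Gy).$$

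Now let $z$ satisfy $\operatorname{dist}(z,Gy)\le t^{3p}$. By invariance we may assume that $y$ is a nearest point of the orbit, so that $z-y$ is orthogonal to $T_y(Gy)$. Since $\Xi(y)=\Xi(x)$, Taylor's formula gives
$$|\Xi(z)-\Xi(x)|\ge\tfrac12\,t^p\operatorname{dist}(z,Gy).\tag{2.9}$$
Consequently, distinct orbits meeting $\mathcal E(x,t)$ are more than $t^{3p}$ apart. Moreover $|\Xi-\Xi(x)|\ge t^{4p}/2$ on the shell $\{\operatorname{dist}(\cdot,Gy)=t^{3p}\}$. Note that $p$ does not depend on $\varepsilon$.

**Step 3. Taylor approximation.** Cover $bD$ by $Ct^{-\varepsilon}$ cubes $Q$ of side $t^{\varepsilon/2n}$. Let $\rho_Q$ be the Taylor polynomial of $\rho$ of degree $N$ at the centre of $Q$. Choose $N$, depending on $\varepsilon$, so large that for small $t$ the $r$-jets of $\rho$ and $\rho_Q$ differ by at most $t^{6p}$ on $Q$. Put
$$Z_Q=\{z\in Q:\ j^r\rho_Q(z)\in\mathcal W,\ \ |\Theta(j^r\rho_Q(z))-\Xi(x)|<t^{4p}/4\}.$$

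At points of $Q$ within $t^{3p}$ of one of our orbits, $\Theta(j^r\rho_Q)$ is defined and differs from $\Xi$ by at most $t^{5p}$. So $Z_Q$ contains $\mathcal E(x,t)\cap Q$ and misses all the shells. Points of $\mathcal E(x,t)\cap Q$ on different orbits therefore lie in different components of $Z_Q$.

The sets $Z_Q$ are fibres of a single semialgebraic family, whose parameters are the cube, the coefficients of $\rho_Q$, $\Xi(x)$ and $t^{4p}$. The number of their components is thus bounded in terms of $N$ [4, §9.3]. Summing over the cubes proves the proposition. ∎

## 3. Proof of main results

**Proof of Theorem 1.2.** By Theorem 2.4, $F$ is smooth on $D\cup S$. Write $\rho'\circ F=\lambda\rho$ there.

Near a point of $S$ the derivative $F'$ is bounded. So (2.2) for $D'$ shows that the Laplacian of $h=\delta'\circ F$ is at most $C_F(|\nabla h|+h)$ there. Hopf's lemma gives $\lambda>0$ on $S$. Since $\Lambda'$ is bounded, (2.1) gives
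$$|J_F|^2\ge c\,\lambda^{n+1}>0\tag{3.1}$$
on each compact subset of $S$, with $c$ independent of $F$.

Let $q\in S$ be the given point. Use the convex coordinates of §2.3, and let $x\in D$ be close to $q$. As $t$ decreases from $1$ to $0$, the slices through $tx$ shrink to $q$. By (3.1), $J_F$ vanishes neither on their boundaries nor at $q$. By the argument principle, $J_F$ has no zero on the slice through $x$.

Let $\varphi$ be a Riemann map onto this slice with $\varphi(0)=x$. Then $\log|J_F\circ\varphi|$ is harmonic, and (3.1) gives
$$\log|J_F(x)|\ \ge\ \frac{n+1}2\cdot\frac1{2\pi}\int_0^{2\pi}\log\lambda(\varphi(e^{i\vartheta}))\,d\vartheta-C.$$

Apply Lemma 2.3 to $F\circ\varphi:\Delta\to D'$. We have $\delta\circ\varphi\le Cs$ on $|\zeta|=e^{-s}$. Letting $s\to0$, we find that the mean of $\log\lambda$ above is at least $m(1)-C$.

Finally, apply (2.5) to $V'\circ F$ on the compact set $\varphi(\{|\zeta|=1/e\})$. This gives $m(1)\ge\log\min_B\delta'\circ F-C$. None of these constants depends on $F$, and the theorem follows. ∎

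Combining Theorem 1.2 with Lemma 2.2(i), we obtain the following for every proper self-mapping $f$. There is a nonempty open set of points $x\in D$ at each of which
$$|J_{f^k}(x)|\ge e^{-Ck}\qquad(k\ge1).\tag{3.2}$$

**Proof of Theorem 1.1(a).** By Montel's theorem, a subsequence $f^{k_i}$ converges to a holomorphic map $h:D\to\overline D$ that sends some point into $D$. The minimum principle for $V\circ h$ gives $h(D)\subset D$. Hence $\min_B\delta\circ f^{k_i}$ is bounded below. By Theorem 1.2, $J_h\not\equiv0$, so $h(D)$ has interior points.

We finish with H. Cartan's argument. After passing to a subsequence, $f^{k_{i+1}-k_i}$ converges to a holomorphic map $R$. Then $R\circ h=h$, so $R$ is the identity. If $f(z)=f(z')$, then $z=R(z)=R(z')=z'$. Thus $f$ is injective and proper, hence an automorphism. ∎

**Proof of Theorem 1.1(b).** Let $d$ be the degree of $f$, and suppose $d\ge2$. Take $U$ from Lemma 2.7 and $\Sigma\subset U$ from Proposition 2.6.

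**Step 1. The mapping is equivariant.** Choose $x\in U\cap S_f$ and a preimage $y=g_1(x)$. Then $f$ is a CR diffeomorphism from $(bD,y)$ to $(bD,x)$. As in the proof of Proposition 2.8, the symmetry algebra is $\mathfrak g$ at both points. So there is a linear bijection $\mathcal A:\mathfrak g\to\mathfrak g$ with
$$f'(z)Xz=(\mathcal AX)f(z)\qquad(X\in\mathfrak g)$$
on $bD$ near $y$. By the boundary uniqueness theorem, this holds on $D$. Integrating gives $f\circ e^{X}=e^{\mathcal AX}\circ f$.

Since $G$ is compact and connected and $f$ is onto, there is a unique homomorphism $\alpha:G\to G$ with
$$f\circ\gamma=\alpha(\gamma)\circ f\qquad(\gamma\in G).$$
It is surjective and has finite kernel. Let $b$ be the order of this kernel. Then $\ker\alpha^k$ has order $b^k$.

**Step 2. We have $b\ge d$.** Fix $k$. Take the point $x\in\Sigma$ and the $d^k/3$ or more preimages $y=g_j(x)$ given by Proposition 2.6.

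The eigenvalues of the Levi form are bounded above. So the bound on $\Lambda(y)$ makes the least eigenvalue at least $e^{-Ck}$. By (2.8), also $\kappa(y)\ge e^{-Ck}$. Hence these preimages belong to $\mathcal E(x,e^{-Ck})$. By Proposition 2.8, they lie on at most $C_\varepsilon e^{\varepsilon k}$ orbits, for every $\varepsilon>0$.

Suppose that $y$ and $\gamma y$ are two of these preimages. Then $\gamma$ lies in $H=(\alpha^k)^{-1}(G_x)$, where $G_x$ is the stabilizer of $x$. The identity component of $H$ fixes $y$, because $f^k$ is injective near $y$. The group $H$ has at most $b^k|\pi_0(G_x)|$ components. The numbers $|\pi_0(G_x)|$ are bounded, since a linear action of a compact group has finitely many orbit types.

Each orbit thus contains at most $Cb^k$ of the preimages, and
$$d^k/3\le C_\varepsilon e^{\varepsilon k}b^k .$$
Letting $k\to\infty$ and then $\varepsilon\to0$ gives $b\ge d\geq2$. If $G$ is trivial, this is already a contradiction.

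**Step 3. The Jacobians are too small.** The group $\ker\alpha^k$ is finite and normal in the connected group $G$, so it is central. Let $Z$ be the identity component of the centre. It is a torus, say of dimension $p$, and it contains at least $c\,2^k$ elements of $\ker\alpha^k$. In particular $p\ge1$.

By the pigeonhole principle, for large $k$ the group $\ker\alpha^k$ contains an element $e^{\tau X}$ with
$$X\in\operatorname{Lie}Z,\qquad\|X\|=1,\qquad0<\tau\le C\,2^{-k/p}.$$

Fix a point $x_*$ satisfying (3.2) whose coordinates, in a basis diagonalizing $Z$, are all nonzero. Then $|Xx_*|\ge c$ for all unit vectors $X\in\operatorname{Lie}Z$. There is also $c_0>0$, independent of $X$, such that $e^{\zeta X}x_*\in D$ whenever $|\operatorname{Im}\zeta|<c_0$.

On this strip, the map $\zeta\mapsto f^k(e^{\zeta X}x_*)$ is holomorphic, bounded independently of $k$, and periodic with period $\tau$. Its $l$-th Fourier coefficient is therefore at most $Ce^{-2\pi|l|c_0/\tau}$. Differentiating at $\zeta=0$ gives
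$$|(f^k)'(x_*)\,Xx_*|\le C\tau^{-1}e^{-2\pi c_0/\tau}.$$
By the Cauchy estimates, $\|(f^k)'(x_*)\|\le C$. Hence
$$|J_{f^k}(x_*)|\le C\exp\big(-c\,2^{k/p}\big).$$
For large $k$ this contradicts (3.2). Therefore $d=1$, and $f$ is an automorphism. ∎

**Proof of Theorem 1.3.** The hypothesis forces $G$ to be trivial. Take $U$ from Lemma 2.7, and let $\Sigma\subset U$ be a closed coordinate ball of $bD$. Let $d$ be the degree of $f$.

By Sard's theorem, almost every $x\in\Sigma$ is a regular value of $f^k|_{bD}$. At each preimage of such a point, the complex linear map $(f^k)'$ is invertible. So $f^k$ has $d^k$ smooth inverse branches $g_j$ near $x$, with distinct values $g_j(x)\in S$. Formulas (2.7) and (2.8) apply to them.

Since $f$ is smooth on $\overline D$, we have $\delta\circ f\le C\delta$. Hence $\ell_j\ge e^{-Ck}$. The area formula and (2.7) give
$$\int_\Sigma\sum_j\big(A_j+\ell_j^{\,n}\big)\,d\sigma\le C\int_{bD}(1+|\Lambda|)\,d\sigma .$$
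So for some $x\in\Sigma$, at least half of the branches satisfy $A_j\le C$ and $\ell_j\le C$.

By (2.7) and (2.8), the corresponding points $g_j(x)$ belong to $\mathcal E(x,e^{-Ck})$. Proposition 2.8 gives $d^k/2\le C_\varepsilon e^{\varepsilon k}$ for all $k$ and all $\varepsilon>0$. Hence $d=1$. ∎
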